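\documentclass[11pt,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,float}
\usepackage{hyperref}
\hypersetup{colorlinks,citecolor=blue}

\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cO{{\mathcal O}}
\newcommand\cS{{\mathcal S}}
\newcommand\cW{{\mathcal W}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\bC{{\mathbb C}}
\newcommand\bF{{\mathbb F}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\fm{{\mathfrak m}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
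\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title[Explicit sixfolds]{Explicit abelian sixfolds on which the Prym--Tyurin construction is optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 14K10, 14C25; Secondary 14G17, 14H40, 14C30}
\keywords{Integral Hodge conjecture, minimal class, products of elliptic curves, supersingular reduction, derived splinters}

\begin{abstract}
We write down principally polarized abelian sixfolds, isogenous to products of elliptic curves, on which a multiple of the minimal curve class is algebraic only if it is a multiple of six times that class. Some of them are defined over fields of transcendence degree $3$. For each prime $p$ there is an analogous statement in dimension $g\geq 2p$, over $\bC$ and in characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

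Let $(X,\Theta)$ be a complex principally polarized abelian variety of dimension $g$, with minimal curve class $\theta=\Theta^{g-1}/(g-1)!$. Let $N(X)$ be the least positive integer $N$ such that $N\theta$ is the class of a $1$-cycle, and let $N_g$ be its value at a very general point of $\cA_g$. By specialization, $N(X)$ always divides $N_g$.

Jacobians show that $N_g=1$ for $g\leq 3$, and Prym varieties show that $N_4$ and $N_5$ divide $2$. Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO} proved that Kanev's Prym--Tyurin construction of exponent $6$ dominates $\cA_6$, so that $N_6\mid 6$. Engel, de Gaay Fortman and Schreieder showed that these bounds are attained: $N_4=N_5=2$ in \cite{EGFS1} and, with the help of a large computer calculation, $N_6=6$ in \cite{EGFS2}. Engel and Schreieder \cite{ES} then proved by hand that every prime $p\leq g/2$ divides $N_g$.

These lower bounds apply to the very general fiber of a maximally degenerating family attached to a regular matroid. The family used in \cite{EGFS2} dominates the $21$-dimensional space $\cA_6$.

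\begin{question}
How special can a sixfold $X$ with $N(X)=6$ be?
\end{question}

We show that it can be very special. For an integer $n\geq 2$ and points $\tau_1,\dots,\tau_g$ of the upper half plane, let $X_n(\tau)=\bC^g/(\bZ^g+\Omega\bZ^g)$ be the principally polarized abelian variety with period matrix
$$
\Omega=
\begin{pmatrix}\tau_1&&\\&\ddots&\\&&\tau_g\end{pmatrix}
+\frac1n
\begin{pmatrix}1&\cdots&1\\ \vdots&&\vdots\\1&\cdots&1\end{pmatrix}.
$$
It is isogenous to a product of $g$ elliptic curves.

\begin{theorem}\label{main}
Let $g=6$. If $j(\tau_1),\dots,j(\tau_6)$ are algebraically independent over $\bQ$, then $N(X_6(\tau))=6$. Moreover, there is a $\tau$ such that $N(X_6(\tau))=6$ and $X_6(\tau)$ is defined over a field of transcendence degree $3$ over $\bQ$.
\end{theorem}

Since $N(X)\mid N_6\mid 6$, this implies the main theorem of \cite{EGFS2}. It is the case $g=n=6$ of the next result. In positive characteristic, we define $N(X)$ using numerical equivalence.

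\begin{theorem}\label{general}
Let $n\geq 2$ be squarefree, let $P$ be its largest prime factor, and let $g\geq 2P$.
\begin{enumerate}
\item If $j(\tau_1),\dots,j(\tau_g)$ are algebraically independent over $\bQ$, then $N(X_n(\tau))=n$. The group of integral Hodge classes in $H_2(X_n(\tau),\bZ)$ modulo algebraic classes is cyclic of order $n$, generated by $\theta$.
\item There is a $\tau$ such that $N(X_n(\tau))=n$ and $X_n(\tau)$ is defined over a field of transcendence degree $P$ over $\bQ$.
\item For each prime $p\leq g/2$, there is a supersingular principally polarized abelian $g$-fold $X$ with $p\mid N(X)$, over an algebraically closed field of transcendence degree $p$ over $\bF_p$.
\end{enumerate}
\end{theorem}

In particular, the factor $3$ of $N_6$ is still present in characteristic $3$. The table compares families on whose very general member $p$ divides $N(X)$. A matroidal family has one degeneration parameter for each element of the matroid.

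\begin{table}[H]
\begin{tabular}{|l|c|c|c|}
\hline
family & prime & $g$ & parameters\\
\hline
$M(K_7)$, \cite{EGFS2} & $3$ & $6$ & $21$\\
$M(K_{1,2,2,2})$, \cite{BSmith} & $3$ & $6$ & $18$\\
Theorem \ref{main} & $3$ & $6$ & $3$\\
\hline
$M(K_{2p+1})$, \cite{ES} & $p$ & $2p$ & $p(2p+1)$\\
$M(K_{3,2p-1})$, \cite{ES} & $p$ & $2p+1$ & $6p-3$\\
Theorem \ref{general} & $p$ & $2p$ & $p$\\
\hline
\end{tabular}
\end{table}

The proof uses no matroids and is independent of \cite{EGFS1,EGFS2,ES}. As in those papers, the starting point is that if $p\nmid N(X)$, then $X$ is a direct factor of a product of Jacobians, up to an isogeny of degree prime to $p$. See \cite{BdGF,Voisin} for the close relation between such splittings and the integral Hodge conjecture. For an abelian scheme $\pi\colon A\to T$ over a smooth projective toric variety in characteristic $p$, we show that this property of the geometric generic fiber forces $R^1\pi_*\cO_A$ to split off from $\tau_{\geq 1}R\pi_*\cO_A$. The curves exist only over an alteration of $T$, and Bhatt's theorem on derived splinters \cite{Bhatt} removes the alteration. We then exhibit a $p$-dimensional family of supersingular abelian $2p$-folds, of the kind introduced by Moret-Bailly \cite{MB}, for which there is no such splitting. Finally, we show that its generic fiber is a reduction of $X_p(\tau)$.

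The obstruction to the splitting is a Koszul class which links a $p$-th exterior power to a Frobenius twist. Classes of this kind, and their appearance in the cohomology of abelian schemes, are central to Petrov's work on the non-decomposability of the de Rham complex \cite{Petrov}.

Over $\bC$, Theorem \ref{general} gives no divisors of $N_g$ beyond those found in \cite{ES}, and it does not determine $N_7$. The gain is in the abelian varieties to which the conclusion applies. Our obstruction needs a base of dimension $p$, so the following remains out of reach.

\begin{question}
Is there a principally polarized abelian sixfold $X$ over $\overline\bQ$ with $N(X)=6$?
\end{question}

\section{Abelian schemes and their splittings}\label{sec:split}

Throughout, $p$ is a prime and $k=\overline\bF_p$.

\subsection{Factors of Jacobians and the minimal class}

\begin{definition}
An abelian variety $A$ over an algebraically closed field is {\it $p$-split} if there are smooth connected projective curves $C_1,\dots,C_r$ and homomorphisms
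$$
A\xrightarrow{\ \alpha\ }\textstyle\prod_i J(C_i)\xrightarrow{\ \beta\ }A
$$
whose composition is multiplication by an integer $m$ prime to $p$.
\end{definition}

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item An extension of algebraically closed fields does not change whether an abelian variety is $p$-split. The property passes to duals, to direct factors, and along isogenies of degree prime to $p$.
\item If $(X,\Theta)$ is principally polarized and $p\nmid N(X)$, then $X$ is $p$-split.
\item Consider a semi-abelian scheme over a discrete valuation ring. If its geometric generic fiber is a $p$-split abelian variety, then so is the abelian part of its geometric special fiber.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (1) follows by spreading out the curves and homomorphisms and specializing them to a rational point. The others are immediate, since Jacobians are self-dual.

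For (2), write a $1$-cycle as $Z=\sum n_i f_{i*}[C_i]$ with $C_i$ smooth, and let $\lambda\colon X\to X^\vee$ be the polarization. The endomorphism $\sum n_i f_{i*}\circ f_i^*\circ\lambda$ of $X$ factors through $\prod J(C_i)$. It is additive in $Z$, depends only on the numerical class of $Z$, and equals $\pm(g-1)!$ for $Z=\Theta^{g-1}$; see \cite{Matsusaka}, or \cite[Secs.~5.4, 11.6]{BL} over $\bC$. So it equals $\pm m$ if $Z$ has class $m\theta$.

For (3), we may assume after a finite extension that $C_i$, $\alpha$ and $\beta$ are defined over the fraction field and that the $C_i$ have semistable reduction. Then $\alpha$ and $\beta$ extend to the identity components of the N\'eron models, and they induce maps on the abelian parts of the special fibers. For $J(C_i)$, this abelian part is the product of the Jacobians of the normalized components of the special fiber of $C_i$.
\end{proof}

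\subsection{Splitting coherent cohomology}

\begin{proposition}\label{retraction}
Let $T$ be a smooth projective toric variety over $k$, and let $\pi\colon A\to T$ be an abelian scheme whose geometric generic fiber is $p$-split. Then the natural map
$$
\iota\colon R^1\pi_*\cO_A[-1]\longrightarrow \tau_{\geq 1}R\pi_*\cO_A
$$
has a left inverse in the derived category of $T$.
\end{proposition}

\begin{proof}
Choose $C_i,\alpha,\beta,m$ for the geometric generic fiber, and let $f_i$ be the composition of an Abel--Jacobi map of $C_i$ with $\beta$. These data are defined over a finite extension of $k(T)$. Take the closures of the graphs of the $f_i$ in projective models, flatten them, and apply the stable modification theorem for relative curves \cite{Temkin}. This gives a proper surjective map $h\colon T'\to T$ from a normal variety, and semistable curves $\pi_i\colon\cC_i\to T'$, such that the $f_i$ extend to maps $\cC_i\to A'=A\times_TT'$. Write $\pi'\colon A'\to T'$ for the projection.

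The group schemes $\Pic^0_{\cC_i/T'}$ are semi-abelian and $T'$ is normal. By \cite[Ch.~I, Prop.~2.7]{FC}, the dual of $\alpha$ therefore extends to a homomorphism $\prod_i\Pic^0_{\cC_i/T'}\to (A')^\vee$. Its differential is a map $\bigoplus_i R^1\pi_{i*}\cO\to R^1\pi'_*\cO$. Since the $\pi_i$ have fibers of dimension one, we can form the composition
$$
\tau_{\geq1}R\pi'_*\cO\xrightarrow{(f_i^*)}\bigoplus_i\tau_{\geq1}R\pi_{i*}\cO=\bigoplus_iR^1\pi_{i*}\cO[-1]\longrightarrow R^1\pi'_*\cO[-1].
$$
On the vector bundle $R^1\pi'_*\cO$ it is multiplication by $m$, because at the generic point it is the differential of $\alpha^\vee\circ\beta^\vee$. As $m$ is invertible in $k$, the analogue of $\iota$ over $T'$ has a left inverse.

It remains to descend. The map $\iota$ has a left inverse if and only if the connecting map $o\colon\tau_{\geq2}R\pi_*\cO\to R^1\pi_*\cO$ is zero. All $R^i\pi_*\cO$ are locally free, so the formation of $o$ commutes with base change. Hence $Lh^*o=0$. By adjunction, the composition
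$$
\tau_{\geq2}R\pi_*\cO\xrightarrow{\ o\ }R^1\pi_*\cO\longrightarrow R^1\pi_*\cO\otimes Rh_*\cO_{T'}
$$
is zero. Now $T$ is globally $F$-regular \cite{KSmith}, so it is a splinter: $\cO_T$ splits off from the direct image of the structure sheaf of any finite cover. By \cite[Thm.~1.4]{Bhatt}, a noetherian splinter in characteristic $p$ is a derived splinter, which means that $\cO_T\to Rh_*\cO_{T'}$ has a left inverse for every proper surjective $h$. Thus $o=0$.
\end{proof}

\subsection{Quotients by infinitesimal subgroups}

Let $T$ be a variety over $k$, with absolute Frobenius $F$. To a subbundle $U$ of a vector bundle $\cW$ on $T$ we attach the Koszul complex
$$
K(U,\cW)=\big[\,\Gamma^pU\to\cW\otimes\Gamma^{p-1}U\to\cdots\to\Lambda^p\cW\,\big]
$$
in degrees $0,\dots,p$, where $\Gamma^j$ denotes divided powers. The projection to $\Lambda^p(\cW/U)[-p]$ is a quasi-isomorphism. Dualizing the $p$-th power map $F^*U^\vee\to\Sym^pU^\vee$ gives a surjection $\Gamma^pU\to F^*U$.

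\begin{definition}
The {\it Koszul class} $\kappa(U,\cW)$ is the morphism $K(U,\cW)\to F^*U$ in the derived category of $T$ which is given by this surjection in degree $0$.
\end{definition}

Let $Y$ be a product of $g$ supersingular elliptic curves over $k$, and put $V=\Lie Y$. The Frobenius kernel $Y[F]$ is isomorphic to $\alpha_p^g$, so we may identify it with the Frobenius kernel of the vector group $V$. For a subbundle $U$ of $V_T=V\otimes\cO_T$, let $G_U\subset Y[F]\times T$ be the Frobenius kernel of $U$. It is a finite flat subgroup scheme with Lie algebra $U$, and
$$
\cO_{G_U}=\Sym(U^\vee)/(s^p: s\in U^\vee).
$$

\begin{proposition}\label{koszul}
Let $T$ be smooth, projective and toric. If the geometric generic fiber of $B=(Y\times T)/G_U$ is $p$-split, then $\kappa(U,V_T)=0$.
\end{proposition}

\begin{proof}
Let $\pi\colon A\to T$ be the dual of $B$. By Lemma \ref{basic}(1), Proposition \ref{retraction} applies to $A$. We compute $R\pi_*\cO_A$ up to a twist by a line bundle on $T$. Such a twist does not affect the conclusion of that proposition.

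Let $e_B$ and $e_Y$ be the zero sections of $B$ and $Y\times T$. Up to a twist, the derived direct image of the Poincar\'e bundle along $A\times_TB\to B$ is $e_{B*}\cO_T[-g]$; see \cite[\S13]{Mumford} and \cite{Laumon}. By base change, $R\pi_*\cO_A$ is therefore $Le_B^*e_{B*}\cO_T[-g]$. The quotient map $Y\times T\to B$ is flat, so
$$
Le_B^*e_{B*}\cO_T\simeq Le_Y^*\cO_{G_U}.
$$
Choose local coordinates $t_1,\dots,t_g$ at the origin of $Y$ which restrict to linear coordinates on $Y[F]\subset V$, and let $v_1,\dots,v_g$ be the dual basis of $V$. Resolve the zero section of $Y\times T$, near its support, by the Koszul complex of the $t_i$. This identifies $Le_Y^*\cO_{G_U}[-g]$ with $\Lambda^\bullet V\otimes\cO_{G_U}$, with differential $\sum_i(v_i\wedge-)\otimes t_i$.

The top graded piece of $\cO_{G_U}$ is a line bundle, and multiplication into it is a perfect pairing. So, after another twist, we may replace the module $\cO_{G_U}$ by its dual $\bigoplus_jD_j$. Here $D_j=\Gamma^jU$ for $j<p$, and $D_p=\ker(\Gamma^pU\to F^*U)$. The differential maps $\Lambda^iV\otimes D_j$ to $\Lambda^{i+1}V\otimes D_{j-1}$. Hence the terms with $i+j=p$ form a direct summand $K'$ of the complex, and there is a short exact sequence of complexes
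$$
0\to K'\to K(U,V_T)\to F^*U\to0.
$$
The cohomology of $K(U,V_T)$ lies in degree $p\geq2$. Thus $H^0(K')=0$, and the first map in the triangle
$$
F^*U[-1]\to K'\to K(U,V_T)\xrightarrow{\ \kappa(U,V_T)\ }F^*U
$$
is isomorphic to the natural map $H^1(K')[-1]\to K'$. That map is a direct summand of a twist of $\iota$, so it has a left inverse. It follows that $\kappa(U,V_T)=0$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We first describe $X_n(\tau)$ algebraically. An {\it $n$-datum of length $g$} over a field of characteristic zero consists of elliptic curves $E_1,\dots,E_g$ and bases $(a_i,b_i)$ of $E_i[n]$ whose Weil pairings $e_n(a_i,b_i)$ are all equal. The subgroup
$$
G=\langle\, a_i-a_j,\ b_1+\cdots+b_g\,\rangle\subset\textstyle\prod_iE_i[n]
$$
is maximal isotropic. So $X=(\prod_iE_i)/G$ has a principal polarization which pulls back to $n$ times the product polarization.

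Over $\bC$, the datum
\begin{equation}\label{datum}
E_i=\bC/(\bZ+n\tau_i\bZ),\quad a_i=\tau_i,\quad b_1=\tfrac1n+\tau_1,\quad b_i=\tfrac1n\ \ (i>1)
\end{equation}
gives $X_n(\tau)$. Multiplying all $a_i$ by a common unit of $\bZ/n$ does not change $G$. Up to this operation, every complex datum has the form \eqref{datum}, because $\mathrm{SL}_2(\bZ)\to\mathrm{SL}_2(\bZ/n)$ is surjective.

Theorem \ref{general} will be deduced from the following statement.

\begin{theorem}\label{reduction}
Let $n$ be squarefree and let $p\mid n$. There is a discrete valuation ring of mixed characteristic $(0,p)$, and an $n$-datum of length $2p$ over its fraction field, such that the associated $X$ has good reduction with the following properties. The geometric special fiber is supersingular, is not $p$-split, and is defined over a field of transcendence degree $p$ over $\bF_p$.
\end{theorem}

We construct the special fiber in Section \ref{sec:toric} and lift it in Sections \ref{sec:elliptic} and \ref{sec:lift}.

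\subsection{A toric family in characteristic $p$}\label{sec:toric}

Let $Y$ be a product of $2p$ supersingular elliptic curves over $k$. Fix a decomposition $V=\Lie Y=V_1\oplus V_2$ and a perfect pairing between $V_1$ and $V_2$. Let $\bP\simeq\bP^{p-1}$ be the space of lines in $V_2$, with tautological line bundle $\ell$. Its annihilator $\ell^\perp$ is a hyperplane subbundle of $V_1\otimes\cO_\bP$. Put
$$
\cW=V_\bP/\ell^\perp=\ell^\vee\oplus(V_2\otimes\cO_\bP),\qquad \cE=\ell^\vee\oplus\ell\subset\cW.
$$
Let $q\colon T\to\bP$ be the bundle of lines in $\cE$, with tautological line bundle $L\subset q^*\cE$. Then $T$ is a smooth projective toric variety of dimension $p$. Let $U\subset V_T$ be the inverse image of $L\subset q^*\cW$.

\begin{proposition}\label{nonsplit}
The geometric generic fiber of $(Y\times T)/G_U$ is not $p$-split.
\end{proposition}

\begin{proof}
By Proposition \ref{koszul}, we must show that $\kappa(U,V_T)\neq0$. Dividing by $\ell^\perp$ gives a quasi-isomorphism from $K(U,V_T)$ to $K\coloneqq K(L,q^*\cW)$, compatible with the map $F^*U\to F^*L=L^p$. So it is enough to prove that the projection $K\to K^0=L^p$ is nonzero in the derived category.

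Let $K^{\geq1}$ be the subcomplex of terms of positive degree. By the exact sequence
$$
\Hom(K^{\geq1}[1],L^p)\xrightarrow{\ \partial\ }\Hom(L^p,L^p)\longrightarrow\Hom(K,L^p),
$$
it suffices to show that $\partial=0$. Since $K^i=q^*\Lambda^i\cW\otimes L^{p-i}$, the source of $\partial$ has a filtration whose graded pieces are subquotients of the groups
$$
H_i\coloneqq H^{i-1}(T,\,q^*\Lambda^i\cW^\vee\otimes L^i),\qquad 1\leq i\leq p.
$$
We have $Rq_*L=0$, so $H_1=0$. For $i\geq 2$ we have $Rq_*L^i=\Gamma^{i-2}\cE\otimes\det\cE[-1]$, so
$$
H_i=H^{i-2}(\bP,\,\Lambda^i\cW^\vee\otimes\Gamma^{i-2}\cE\otimes\det\cE).
$$
The bundle on the right is a direct sum of line bundles on $\bP^{p-1}$. Hence $H_i=0$ for $3\leq i\leq p$. Finally, $\det\cE$ is trivial and $H^0(\bP,\ell)=0$, so $H_2=\Lambda^2V_2^\vee$.

Let $k^\times$ act on $V_1$ with weight $-1$ and on $V_2$ with weight $1$. This induces actions on $T$, $L$ and $K$, and $\partial$ is equivariant. The action on $\det\cE$ is trivial, so the source of $\partial$ has weight $-2$. The target $\Hom(L^p,L^p)=k$ has weight $0$. Therefore $\partial=0$.
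\end{proof}

\subsection{Elliptic curves with supersingular reduction}\label{sec:elliptic}

Let $E$ be a supersingular elliptic curve over $k$. We use standard facts on its universal deformation, for which see \cite[Ch.~3]{Katz}. The formal group has a parameter $z$ on which the Teichm\"uller roots of unity in $\bZ_p$ act linearly. The deformation ring is $W(k)[[u]]$, where $u$ is the coefficient of $z^p$ in $[p](z)$. All exponents in $[p](z)$ are congruent to $1$ modulo $p-1$, and modulo $p$ this series is a series in $z^p$. Hence
\begin{equation}\label{pseries}
[p](z)\equiv pz+uz^p+\varepsilon(u)z^{p^2}\pmod{pz^{p+1},\ z^{p^2+1}},
\end{equation}
where $\varepsilon(u)$ is a unit.

Let $O$ be a discrete valuation ring, finite over $W(k)$, which contains the $p$-th roots of unity and elements $\varpi$ and $\gamma$ with
$$
\varpi^{p^2}=p,\qquad \varepsilon(0)\gamma^{p-1}=\varpi^p.
$$
Let $\fm$ be its maximal ideal. Comparing valuations gives $\gamma\in\varpi\fm$ and $\gamma^{p^2-1}\in p\fm$. Let $R_*$ be the $\fm$-adic completion of $O[y,y^{-1}]$, which is a domain.

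\begin{lemma}\label{curves}
There is a deformation $E_y$ of $E$ over $R_*$, constant modulo $\fm$, with $p$-torsion points $a$ and $b$ such that the following hold.
\begin{enumerate}
\item $z(b)=\varpi y$ and $z(a)=\gamma\nu$, where $\nu\equiv y^{-p}\pmod\fm$.
\item On each fiber of characteristic zero, $(a,b)$ is a basis of the $p$-torsion, and $e_p(a,b)$ is a fixed root of unity in $O$.
\item The point $a$ generates the finite flat subgroup $C=\{z^p=(\gamma\nu)^{p-1}z\}$. The formal group of $E_y/C$ has a parameter $z'$ which pulls back to $z^p$ modulo $\fm$, and $z'(b)\equiv\varpi^py^p\pmod{\varpi^p\fm}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide the equation $[p](\varpi y)=0$ by $(\varpi y)^p$. By \eqref{pseries}, it becomes
$$
u=-\varepsilon(u)(\varpi y)^{p^2-p}+\varpi^{p^2-p+1}f(u)
$$
with $f\in R_*[[u]]$. By successive approximation there is a solution $u\in\fm R_*$, which defines $E_y$ and $b$. It satisfies $u\gamma^{p-1}/p\equiv-y^{p^2-p}\pmod\fm$.

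Next, divide the equation $[p](\gamma\nu)=0$ by $p\gamma\nu$. The result is a restricted power series in $\nu$ over $R_*$, congruent modulo $\fm$ to $1-y^{p^2-p}\nu^{p-1}$. Hensel's lemma gives a root $\nu\equiv y^{-p}$, which defines $a$. This proves (1).

The nonzero multiples of $a$ have coordinates $\omega\gamma\nu$ with $\omega^{p-1}=1$, which gives the equation of $C$. The coordinate of $b$ differs from that of any multiple of $a$ by $\varpi$ times a unit. So $(a,b)$ is a basis after inverting $p$. Its Weil pairing is a root of unity in the domain $R_*$, hence lies in $O$. This proves (2).

For (3), take for $z'$ the norm of $z$, whose pullback is the product of the translates of $z$ by the $p$ multiples of $a$. Each translate is congruent to $z$ modulo $\fm$, and its value at $b$ is congruent to $\varpi y$ modulo $\varpi\fm$.
\end{proof}

\subsection{Lifting the toric family}\label{sec:lift}

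\begin{proof}[Proof of Theorem \ref{reduction}]
Put $g=2p$. It suffices to treat the case $n=p$. Indeed, after a finite extension, a $p$-datum can be completed to an $n$-datum, and this changes $X$ by an isogeny of degree prime to $p$.

\smallskip\noindent{\it Step 1: the elliptic curves.}
Let $R_0\supset O$ be a complete discrete valuation ring with maximal ideal $\fm R_0$, containing units $y_1,\dots,y_{p-1}$ whose residues are algebraically independent over $k$ and generate the residue field $k_0$. Choose $\zeta\in O$ with $\zeta^{p+1}=-1$. In the ring $R=R_0[[t]]$, put
$$
y_p=1,\qquad y_{p+i}=\zeta y_i\ \ (1\leq i<p),\qquad y_{2p}=\zeta+t.
$$
Then
\begin{equation}\label{fermat}
\sum_{i=1}^gy_i^{p+1}=1+(\zeta+t)^{p+1}\equiv\zeta^pt\pmod{\fm,\ t^2}.
\end{equation}
Let $E_i,a_i,b_i,C_i,\nu_i,z_i,z_i'$ be the objects over $R$ obtained from Lemma \ref{curves} by substituting $y=y_i$.

\smallskip\noindent{\it Step 2: the quotient by the $a_i-a_j$.}
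The substitution $z_i=\nu_is$ identifies $C_i$ with $C_0=\Spec R[s]/(s^p-\gamma^{p-1}s)$ and takes $a_i$ to the point $s=\gamma$. The resulting group laws on $C_0$ agree on the generic fiber, so they agree by flatness. Let $H$ be the kernel of the sum map $\prod_iC_i\to C_0$. It is finite and flat, and its generic fiber is generated by the $a_i-a_j$. We obtain isogenies of abelian schemes over $R$,
$$
\textstyle\prod_iE_i\xrightarrow{\ \rho\ }\cB\coloneqq(\prod_iE_i)/H\xrightarrow{\ \psi\ }\prod_i(E_i/C_i),\qquad\ker\psi=C_0.
$$
Let $w_0$ be a function on the formal group of $\cB$ which restricts to $s$ on $C_0$, and put $w_i=\psi^*z_i'$ for $1\leq i\leq g$. Since $w_1,\dots,w_g$ cut out $C_0$, the functions $w_0,\dots,w_g$ generate the ideal of the zero section.

The restriction of $\rho^*w_0$ to $\prod_iC_i$ is the sum map. Modulo $\fm$, this subgroup is the Frobenius kernel of $E^g$. Therefore the linear term of $\rho^*w_0$ is congruent modulo $\fm$ to
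\begin{equation}\label{linear}
\textstyle\sum_i\nu_i^{-1}z_i\equiv\sum_iy_i^pz_i,
\end{equation}
and $\Lie H$ is, modulo $\fm$, the kernel of this linear form. Put $\chi=\rho(b_1,\dots,b_g)$. As $z_i(b_i)=\varpi y_i$, it follows from \eqref{linear} and \eqref{fermat} that
$$
w_0(\chi)=\varpi h(t),\qquad h(t)\equiv\zeta^pt\pmod{\fm,\ t^2}.
$$

\smallskip\noindent{\it Step 3: the quotient by $b_1+\cdots+b_g$.}
Let $R_1\supset R_0$ be a complete discrete valuation ring with maximal ideal $\fm R_1$, containing a unit $c$ whose residue $\bar c$ is transcendental over $k_0$ and generates the residue field. By Hensel's lemma, there is $t_0\in\fm R_1$ with $h(t_0)=\varpi^{p-1}c$. From now on we work over $R_1$, by means of $t\mapsto t_0$. By Lemma \ref{curves}(3),
\begin{equation}\label{direction}
(w_0(\chi),\dots,w_g(\chi))\equiv\varpi^p\,(c,y_1^p,\dots,y_g^p)\pmod{\varpi^p\fm}.
\end{equation}
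Let $D\subset\cB$ be the schematic closure of the group of order $p$ generated by $\chi$ in the generic fiber. Then $\cB/D$ is an abelian scheme over $R_1$. Its generic fiber is the abelian variety $X$ attached to the $p$-datum $(E_i,a_i,b_i)$.

We denote special fibers by a bar. As $\bar\cB$ is supersingular, $\bar D\simeq\alpha_p$. Hence $\cO_D$ has an $R_1$-basis $1,x,\dots,x^{p-1}$ with $x$ in the augmentation ideal. Write $w_i|_D=\sum_{j\geq1}c_{ij}x^j$. The vector $(\bar c_{i1})_i$ is nonzero and spans $\Lie\bar D$ in the coordinates $dw_0,\dots,dw_g$. Since $x(\chi)$ is a nonzero element of $\fm R_1$, we have $w_i(\chi)/x(\chi)\equiv c_{i1}\pmod\fm$. By \eqref{direction},
\begin{equation}\label{tangent}
\Lie\bar D\text{ is spanned by }(\bar c,\bar y_1^p,\dots,\bar y_g^p).
\end{equation}

\smallskip\noindent{\it Step 4: the special fiber.}
We have $\bar\zeta\in\bF_{p^2}$, so $E$ has an endomorphism $\phi$ with differential $\bar\zeta$. The abelian subvariety
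$$
\Delta=\{(x_i)\in E^g: x_{p+i}=\phi(x_i)\text{ for }1\leq i\leq p\}
$$
is a direct factor of $E^g$. So
$$
Y\coloneqq E^g/\Delta[F]\simeq(E^g/\Delta)\times\Delta^{(p)}
$$
is a product of $2p$ supersingular elliptic curves. Accordingly, $\Lie Y=V_1\oplus V_2$ with
$$
V_1=\Lie(E^g)/\{z_{p+i}=\bar\zeta z_i\},\qquad
V_2=\{z'_{p+i}=\bar\zeta^pz'_i\}\subset\Lie\,(E^{(p)})^g.
$$
The Frobenius of $E^g$ factors through a map $Y\to(E^{(p)})^g$, whose differential is the projection to $V_2$. Since $1+\bar\zeta^{p+1}=0$, the form $\sum_{i=1}^gz_iz_i'$ induces a perfect pairing between $V_1$ and $V_2$. We are thus in the situation of Section \ref{sec:toric}.

The vector $(\bar y_1^p,\dots,\bar y_g^p)$ spans a line $\ell\subset V_2\otimes k_0$, which lies over the generic point of $\bP$. A subgroup scheme killed by Frobenius is determined by its Lie algebra. So \eqref{linear} shows that $\bar H$ contains $\Delta[F]$ and that $\bar\cB=Y/G_{\ell^\perp}$. Hence $\cW=\ell^\vee\oplus V_2$, being the Lie algebra of the subgroup $Y[F]/G_{\ell^\perp}$, is a subspace of $\Lie\bar\cB$. On this subspace, $d\bar\psi$ is the projection to $V_2$. The kernel of $d\bar\psi$ is the line $\Lie\bar C_0$, so it equals $\ell^\vee$, and
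$$
(d\bar\psi)^{-1}(\ell)=\ell^\vee\oplus\ell.
$$
The forms $dw_0$ and $dw_p$ are coordinates on this plane. They are defined over $k_0$, because $\bar t_0=0$. By \eqref{tangent}, $\Lie\bar D$ is the line $dw_0=\bar c\,dw_p$ in this plane. As $\bar c$ is transcendental over $k_0$, the pair $(\ell,\Lie\bar D)$ lies over the generic point of $T$. At this point $\bar D=G_U/G_{\ell^\perp}$, and so
$$
\bar\cB/\bar D=Y/G_U.
$$
This abelian variety is supersingular and is defined over $k(T)$. By Proposition \ref{nonsplit}, it is not $p$-split.
\end{proof}

\subsection{Conclusion}

Let $\cA_g^*$ be the minimal compactification of the coarse moduli space $\cA_g$ over $\bZ$. By \cite[Ch.~V, Thm.~2.3]{FC}, it is projective and is stratified by the spaces $\cA_h$ with $h\leq g$, and the limit of a semi-abelian degeneration is the moduli point of the abelian part of its special fiber. For $x\in\cA_g^*$, let $X_x$ be the corresponding abelian variety over an algebraic closure of the residue field. Any specialization is realized by a discrete valuation ring. So semistable reduction and Lemma \ref{basic}(3) give:
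\begin{itemize}
\item[$(*)$] If $x\in\cA_g$ specializes to $x'\in\cA_g^*$ and $X_x$ is $p$-split, then so is $X_{x'}$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{general}]
Let $Z_g\subset\cA_{g,\bQ}$ be the locus of abelian varieties attached to $n$-data of length $g$. It is closed, since the $E_i$ have good reduction whenever $X$ does. Its complex points are the $X_n(\tau)$, so it is geometrically irreducible of dimension $g$. Let $\cZ$ be its closure in $\cA_g^*$.

Letting $\tau_{2p+1},\dots,\tau_g$ tend to $i\infty$, we see that $\cZ$ contains $Z_{2p}$ for each $p\mid n$. By Theorem \ref{reduction}, $\cZ$ therefore contains a point $\xi_p$ of characteristic $p$ such that $X_{\xi_p}$ is not $p$-split and the closure of $\xi_p$ has dimension at most $p$.

The lattice $H_1(X_n(\tau),\bZ)$ has the symplectic basis $e_i$, $f_i=\tau_ie_i+v/n$, where $v=\sum_je_j$. In $H_2=\Lambda^2H_1$, the minimal class and the images of the curves \eqref{datum} are
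$$
\theta=\textstyle\sum_ie_i\wedge f_i,\qquad[E_i]=e_i\wedge(nf_i-v).
$$
Thus $n\theta=\sum_i[E_i]$, and $N(X_n(\tau))\mid n$ for every $\tau$. Since $n$ is squarefree, $(*)$ and Lemma \ref{basic} show:
\begin{itemize}
\item[$(**)$] If $X_n(\tau)$ lies over a point of $Z_g$ which specializes to $\xi_p$ for every $p\mid n$, then $N(X_n(\tau))=n$.
\end{itemize}

(1) If the $j(\tau_i)$ are algebraically independent, then $X_n(\tau)$ lies over the generic point of $Z_g$, so $N(X_n(\tau))=n$ by $(**)$. The $E_i$ are pairwise non-isogenous, so the $[E_i]$ span the rational Hodge classes in $H_2$. A combination $\sum r_i[E_i]$ is integral if and only if all $nr_i$ and all $r_i-r_j$ are integers. Hence the integral Hodge classes are generated by $\theta$ and the $[E_i]$, which gives the second claim.

(2) Let $\bZ_{(n)}$ be the semilocalization of $\bZ$ at the primes dividing $n$. By descending induction on $r$, for $g\geq r\geq P$, we construct an integral closed subscheme $\cS_r\subset\cZ\otimes\bZ_{(n)}$ which contains all $\xi_p$, and whose generic fiber is geometrically irreducible of dimension $r$ and meets $\cA_g$. We start with $\cS_g=\cZ\otimes\bZ_{(n)}$.

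Suppose that $\cS_r$ is given with $r>P$. Its closed fibers have pure dimension $r$, so none of their components lies in the closure of a point $\xi_p$. By prime avoidance, some very ample line bundle on $\cS_r$ has a section $f$ which vanishes at all $\xi_p$ but on no component of a closed fiber. For any section $f'$, the section $f+nf'$ has the same properties. Such sections are Zariski dense in the space of sections on the generic fiber. By Bertini's theorem, we may therefore assume that the zero locus of $f$ on the generic fiber is geometrically irreducible and meets $\cA_g$. Every component of $\{f=0\}\subset\cS_r$ has codimension one, so none lies in a closed fiber. Hence $\{f=0\}$ is irreducible, and we let $\cS_{r-1}$ be its reduction.

The generic point of $\cS_P$ lies in $Z_g$, specializes to every $\xi_p$, and has a residue field of transcendence degree $P$ over $\bQ$. Embed this field in $\bC$ and apply $(**)$.

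(3) Apply Theorem \ref{reduction} with $n=p$, and take the product of the principally polarized special fiber with $E^{g-2p}$. By Lemma \ref{basic}(1), this product $X$ is not $p$-split. So $p\mid N(X)$ by Lemma \ref{basic}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply parts (1) and (2) of Theorem \ref{general} with $n=6$, $P=3$ and $g=6$.
\end{proof}

\end{document}
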